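\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Hypersurfaces which violate the local-global principle]{Vojta's inequality and the density of hypersurfaces of general type which violate the local-global principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Poonen and Voloch conjectured that almost all hypersurfaces of degree $d \geq n+2$ in $\PP^{n}$ over $\Q$ have no rational points.
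We deduce this conjecture, for all but finitely many pairs $(n, d)$, from Vojta's height inequality for rational points, of which proofs were announced in December 2026.
In particular, if $n$ is large, the result covers every degree for which the hypersurface is of general type.
We show in fact that the soluble forms have upper Banach density zero.
It follows that almost all everywhere locally soluble hypersurfaces of these degrees violate the local-global principle, with no Brauer-Manin obstruction if $n \geq 4$.
The main difficulty is that such hypersurfaces may contain many rational curves, on which Vojta's inequality says nothing.
We overcome it by an unconditional theorem on the short vectors of the lattice of symmetric tensors modulo the $d$-th power of a rational point.
\end{abstract}

\maketitle

\section{Introduction}

A homogeneous form over $\Q$ violates the local-global principle if it has a non-trivial zero over $\R$ and over every $\Q_{p}$, but none over $\Q$.
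By the theorem of Minkowski and Hasse, this never happens in degree $2$.
Selmer \cite{Selmer} showed that it happens for $3X^{3}+4Y^{3}+5Z^{3}$, and Fujiwara \cite{Fujiwara} found a quintic example.
After the work of several authors, Hirakawa \cite{Hirakawa} completed the construction of infinitely many non-singular ternary counterexamples in every degree $\geq 3$.

These forms have very special shapes, and they have density zero among all forms.
It is natural to ask whether a \emph{typical} form of large degree, in any number of variables, is a counterexample.
Let $n, d \geq 2$, and let $V \simeq \Z^{m}$ be the group of integral forms of degree $d$ in $n+1$ variables.
We call $f \in V$ \emph{soluble} if it has a zero in $\PP^{n}(\Q)$.
Let $N_{\mathrm{tot}}(T)$ be the number of $f \in V$ with coefficients in $[-T, T]$.
Let $N_{\mathrm{loc}}(T)$ and $N(T)$ count those among them which are everywhere locally soluble and soluble respectively.
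Poonen and Voloch proved the following theorem and formulated the following conjecture.

\begin{theorem}[{\cite[Theorem 3.6]{PV}}] \label{PV_local}
If $(n, d) \neq (2, 2)$, then $N_{\mathrm{loc}}(T)/N_{\mathrm{tot}}(T)$ tends to a positive limit as $T \to \infty$.
\end{theorem}

\begin{conjecture}[{\cite[Conjecture 2.2 (i)]{PV}}] \label{PV_conj}
If $d \geq n+2$, then $N(T)/N_{\mathrm{tot}}(T) \to 0$.
\end{conjecture}

The condition $d \geq n+2$ means that a non-singular hypersurface of degree $d$ in $\PP^{n}$ is of general type.
In the opposite range $d \leq n$, almost all hypersurfaces satisfy the local-global principle.
This is due to Browning, Le Boudec, and Sawin \cite{BLS}, and to Browning and Zanoli \cite{BZ} for cubic surfaces.
On the boundary $d = n+1$, Bhargava \cite{Bhargava_cubic} proved that a positive proportion of plane cubics violate it.
For hyperelliptic curves, he also proved that the upper density of soluble curves tends to $0$ as the genus grows \cite{Bhargava_hyp}.
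His arguments rest on descent, which is not available on a simply connected variety.
For $n \geq 4$, even the existence of one non-singular counterexample was obtained by Sarnak and Wang \cite{SW} and by Poonen \cite{Poonen} only under conjectures of Lang.

Our arithmetic input is the case of Vojta's conjecture with empty divisor and with ground field $\Q$.

\begin{conjecture}[{Vojta's inequality, \cite[Conjecture 3.4.3]{Vojta}}] \label{Vojta}
Let $X$ be a non-singular projective variety over $\Q$ with canonical divisor $K_{X}$, let $L$ be an ample divisor, and let $\epsilon > 0$.
Then
\[
	h_{K_{X}}(P) \leq \epsilon h_{L}(P) + O(1)
\]
for all $P \in X(\Q)$ outside a proper Zariski closed subset.
\end{conjecture}

This statement is contained in the recent preprint \cite[Theorem A]{OpenAI}, as quoted in \cite[Theorem 2.2]{Conductor}.
Another proof was announced by Alp\"oge and a collaborator (see \cite{Uniformity}).
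We have not checked these proofs, so we keep the statement as an explicit hypothesis.
It is the only hypothesis of this article.

\begin{theorem}[Main theorem] \label{main}
There exists an absolute constant $n_{0}$ with the following property.
Assume Conjecture \ref{Vojta}.
Let $n \geq 2$, and suppose that
\[
	n \geq n_{0} \ \text{and} \ d \geq n+2, \qquad \text{or} \qquad d \geq 2n+1.
\]
Then, as $T \to \infty$, a cube of side $T$ in $V$ contains $o(T^{m})$ soluble forms, uniformly in the position of the cube.

In particular, Conjecture \ref{PV_conj} holds for all but finitely many pairs $(n, d)$.
\end{theorem}

\begin{corollary} \label{main_cor}
Assume Conjecture \ref{Vojta}, and let $(n, d)$ be as in Theorem \ref{main}.
Then $100\%$ of the everywhere locally soluble forms in $V$ define non-singular hypersurfaces which violate the local-global principle.
If $n \geq 4$, none of these violations is explained by the Brauer-Manin obstruction.
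\end{corollary}

Combined with \cite{BLS}, this locates the threshold exactly for $n \geq n_{0}$.
Among the everywhere locally soluble hypersurfaces in $\PP^{n}$, the proportion of soluble ones is $1$ if $d \leq n$, and it is $0$ if $d \geq n+2$.

Let us explain why Theorem \ref{main} is not a formal consequence of Conjecture \ref{Vojta}.
On a given hypersurface, the conjecture only confines the rational points to a proper closed subset.
This subset cannot be ignored: if $d \leq 2n-3$, every hypersurface contains lines, and for $d$ close to $n$ there are also rational curves of higher degree.
One has to exclude that such subvarieties, or others which we cannot list, supply a rational point for a positive proportion of forms.
The case $d \geq 2n+1$ is the easy one.
It is an arithmetic form of the variational argument of Clemens \cite{Clemens}, Ein \cite{Ein}, and Voisin \cite{Voisin} on subvarieties of generic hypersurfaces.
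Clemens and Ran \cite{CR} extended that geometric argument to degrees of about $3n/2$.
The point of Theorem \ref{main} is to reach $d = n+2$.

We do not classify subvarieties.
Suppose that many forms $f$ have a rational zero $x$.
We attach to $x$ several linear spaces by the geometry of numbers, and we apply Vojta's inequality to the variety which interpolates $f$, $x$, and these spaces.
This produces many short vectors in the lattice of symmetric tensors modulo $x^{\otimes d}$, as if $x$ lay on a curve of low degree and small height.
Instead of constructing the curve, we construct a space $B$ which plays the role of its span in degree $2$.
Then we forget $x$ and apply Vojta's inequality to the pairs $(f, B)$ alone.
It fails by a factor of order $n$.

Besides the variational argument, we borrow two ideas.
The use of fibre powers in \S2 follows Caporaso, Harris, and Mazur \cite{CHM}, and is in the spirit of Roth's theorem with moving targets \cite{Vojta_moving}.
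The use of slopes of lattices follows Bost \cite{Bost} and, for tangent spaces at rational points, Peyre \cite{Peyre}.

The article is organized as follows.
In \S2, we construct a sequence of tangent spaces from a dense set of soluble forms.
This is the only place where Conjecture \ref{Vojta} is used.
In \S3, we reduce Theorem \ref{main} to the key Theorem \ref{key}, which says that no such sequence exists, and we treat the case $d \geq 2n+1$.
In \S4, we prove Theorem \ref{key} for $d \geq n+2$ and $n \geq n_{0}$.

\section{Construction of tangent spaces from soluble forms}

A \emph{lattice} is a free $\Z$-module $L$ of finite rank with a Euclidean norm on $L \otimes \R$.
A \emph{subspace} of $L$ is a subspace of $L \otimes \Q$, which we identify with its intersection with $L$.
Subspaces, quotients, duals, direct sums, and tensor products are lattices in the natural way.
Surjectivity of a map is always understood over $\Q$.

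We write $h(L)$ for the logarithm of the covolume and put $\deg L = -h(L)$.
Thus $\deg L = \deg L' + \deg L/L'$ for every subspace $L'$, and $\deg L^{\vee} = -\deg L$.
If $\lambda_{1} \leq \dots \leq \lambda_{r}$ are the successive minima of $L$, we call the numbers $-\log \lambda_{i}$ the \emph{slopes} of $L$, and we put
\[
	\mu(L) = -\log \lambda_{1}, \qquad a(L) = \log \lambda_{r}.
\]
For $\beta \in \R$, let $L(\beta)$ be the subspace spanned by the vectors of norm $\leq e^{-\beta}$.

\begin{lemma} \label{lattice}
The following hold up to errors bounded in terms of the ranks.
\begin{enumerate}
\item
$\deg L$ is the sum of the slopes of $L$.
The degree of a subspace of rank $r$ is at most the sum of the $r$ largest slopes of $L$.

\item
The slopes of $L^{\vee}$ are the negatives of those of $L$, and the slopes of $L \otimes L'$ are the pairwise sums.
The slopes of $L(\beta)$ are the slopes $\geq \beta$ of $L$, and those of $L/L(\beta)$ are the remaining ones.

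\item
Let $L \to L'$ be an injective homomorphism of operator norm $\leq e^{-t}$ whose image spans the subspace $L''$.
Then $\deg L \leq \deg L'' - t \rk L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Minkowski's second theorem, $L$ has a basis which is adapted to the successive minima and is orthogonal up to bounded distortion (see \cite[Ch.\ V and VIII]{Cassels}).
This gives (1) and (2).
Part (3) is a comparison of volumes.
\end{proof}

When (3) applies with $t = 0$, we say that $L$ \emph{embeds} in $L'$.

Let $S$ be a fixed lattice.
A subspace $B$ of $S$ is a rational point of a Grassmannian, of height $h(B)+O(1)$.
The tangent space at this point is the lattice
\[
	T_{B} = \Hom(B, S/B).
\]
The slopes of $B^{\vee}$ are $\geq -O(1)$ and have sum $h(B)+O(1)$, and the same is true of $S/B$.
Hence every subspace $D$ of $T_{B}$ satisfies both
\begin{align}
	\deg D &\leq \rk S \cdot h(B) + O(1), \label{Gr1} \\
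	\deg D &\leq \rk B \cdot h(B) + \rk D \cdot a(B) + O(1). \label{Gr2}
\end{align}
For a rational point $P = (B_{i})$ of a product of Grassmannians, we put $h(P) = \sum_{i} h(B_{i})$.
The tangent space at $P$ of any subvariety defined over $\Q$ is a subspace of $\bigoplus_{i} T_{B_{i}}$, so it has a degree.

Let $S_{j}$ be the lattice of symmetric tensors in $(\Z^{n+1})^{\otimes j}$ with the standard norm.
Every subspace $F$ of $S_{j}$ has $h(F) \geq 0$.
We represent $x \in \PP^{n}(\Q)$ by a primitive vector of $S_{1}$, and we write
\[
	H = \log |x|, \qquad x^{j} = x^{\otimes j}, \qquad x \cdot w = x \otimes w + w \otimes x.
\]
We identify $V$ with $S_{d}^{\vee}$ so that $\langle f, x^{d} \rangle = f(x)$.

A \emph{rule} $\Phi$ assigns to each $x \in \PP^{n}(\Q)$ a list $\Phi(x)$, of fixed length, of subspaces of $S_{1}$ or $S_{2}$.
The first member is the line $x$ itself.
The others may depend on $x$ in an arbitrary, non-algebraic way.
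We consider subspaces
\[
	\tau \subset V \oplus \bigoplus_{B \in \Phi(x)} T_{B},
\]
and denote the components of an element of $\tau$ by $v$ and $\dot{B}$.
We also write $\dot{x}$ for the value of $\dot{x} \in T_{x}$ at the vector $x$.
For a sublist $J$, let $\tau_{J}$ be the subspace of $V \oplus \bigoplus_{B \in J} T_{B}$ spanned by the projection of $\tau$.

Finally, for $\mathcal{S} \subset V$, let $\delta_{k}(\mathcal{S})$ be the maximal density of $\mathcal{S}$ in a translate of $\{1, \dots, k\}^{m}$.
By tiling large cubes with small ones, we see that $\delta_{k}(\mathcal{S})$ converges to $\inf_{k} \delta_{k}(\mathcal{S})$.
This number is the \emph{upper Banach density} of $\mathcal{S}$.
It is subadditive in $\mathcal{S}$.

The goal of this section is the following proposition.

\begin{proposition} \label{recipe}
Assume Conjecture \ref{Vojta}, and suppose that the soluble forms have positive upper Banach density.
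Then, for every rule $\Phi$, there exists a sequence of pairs $(x, \tau)$ satisfying the following conditions:
\begin{enumerate}
\item
$H \to \infty$, and $\tau \to V$ is surjective.

\item
If an element of $\tau$ has $\dot{x} = 0$, then it has $v(x) = 0$.

\item
Let $B, B'$ be members of $\Phi(x)$.
If $B \subset B'$, then $\dot{B}'|_{B} \equiv \dot{B} \bmod B'$ on $\tau$.
If $x^{2} \in B$, then $\dot{B}(x^{2}) \equiv x \cdot \dot{x} \bmod B$ on $\tau$.

\item
For every sublist $J$, either $\tau_{J} = V \oplus 0$ throughout the sequence, or
\[
	h(J) \to \infty \quad \text{and} \quad \deg \tau_{J} \geq -o(h(J)).
\]
\end{enumerate}
\end{proposition}

In the next two lemmas, we assume Conjecture \ref{Vojta}, and $\mathcal{A}$ denotes a product of Grassmannians with a fixed projective embedding.

\begin{lemma}[fixed variety] \label{fixed}
Let $\mathcal{X} \subset \mathcal{A}$ be an integral closed subvariety over $\Q$, and let $\epsilon > 0$.
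Then $\deg T_{P}\mathcal{X} \geq -\epsilon h(P) - O(1)$ for all $P \in \mathcal{X}(\Q)$ outside a proper closed subset.
\end{lemma}

\begin{proof}
We may assume that $\mathcal{X}$ is geometrically integral, since otherwise its rational points are not dense.
Take a resolution $\pi \colon X \to \mathcal{X}$ on which the Gauss map to the Grassmann bundle of $T\mathcal{A}$ is a morphism.
Then the tangent spaces of $\mathcal{X}$ extend to a subbundle $\mathcal{T} \subset \pi^{*}T\mathcal{A}$.
On a dense open set, $\deg T_{P}\mathcal{X}$ is the height of $P$ attached to $\det \mathcal{T}$, computed with the standard integral model and metric of the Grassmann bundle.
The map $TX \to \mathcal{T}$ is generically an isomorphism, so $K_{X} + \det \mathcal{T}$ is effective.
Hence $\deg T_{P}\mathcal{X} \geq -h_{K_{X}}(P) - O(1)$ on a dense open set.
Since $h$ is the height of a big divisor on $X$, an ample height on $X$ is $O(h(P))+O(1)$ on a dense open set.
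Now apply Conjecture \ref{Vojta} to $X$.
\end{proof}

Let $W_{k} \subset \mathcal{A}$ be geometrically integral closed subvarieties over $\Q$ of positive dimension and bounded degree.
Let $\nu_{k}$ be finitely supported probability measures on $W_{k}(\Q)$.
We call $(\nu_{k})$ \emph{generic} if, for each fixed $e$, the largest measure of a hypersurface of degree $e$ not containing $W_{k}$ tends to $0$.
No bound is imposed on the heights of the $W_{k}$.

\begin{lemma}[moving varieties] \label{moving}
If $(\nu_{k})$ is generic, then for every $\epsilon > 0$,
\[
	\nu_{k}\{ P : \deg T_{P}W_{k} < -\epsilon h(P) \} \to 0.
\]
\end{lemma}

\begin{proof}
Suppose not.
We pass to a subsequence and replace $\nu_{k}$ by its normalized restriction to the displayed set.
It remains generic.
Let $\eta_{k}$ be a median of $h$ with respect to $\nu_{k}$.
By genericity and Northcott's theorem, $\eta_{k} \to \infty$.

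Fix $e$ such that every $W_{k}$ is the zero set of the space $z_{k}$ of forms of degree $e$ vanishing on it.
For large $k$, a form of degree $e$ belongs to $z_{k}$ as soon as it vanishes at the points of height $\leq \eta_{k}$ in the support of $\nu_{k}$.
Thus $z_{k}$ is defined by boundedly many linear equations of height $O(\eta_{k})$, and $h(z_{k}) = O(\eta_{k})$.

After passing to a subsequence, the $z_{k}$ lie in an integral subvariety $Z$ of a Grassmannian, and eventually leave every proper closed subset of $Z$.
Let $\mathcal{W} \subset Z \times \mathcal{A}$ be the universal zero set with its reduced structure.
Its fibres over the dense set $\{z_{k}\}$ are geometrically irreducible.
Hence, over a dense open subset of $Z$, it is flat with geometrically integral fibres.
For $M \geq 1$, its $M$-th fibre power over this open set is therefore integral.
Let $\mathcal{X} \subset Z \times \mathcal{A}^{M}$ be the closure of this fibre power.
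Let $\mathcal{X}'$ be the exceptional set given by Lemma \ref{fixed} for $\mathcal{X}$ and $\epsilon/2$.

For large $k$, the fibre of $\mathcal{X}$ over $z_{k}$ is $W_{k}^{M}$, and one of the finitely many equations of $\mathcal{X}'$ does not vanish on it.
By genericity, we can choose points $P_{1}, \dots, P_{M}$ of the support of $\nu_{k}$, one after another, such that $h(P_{i}) \geq \eta_{k}$ and $P = (z_{k}, P_{1}, \dots, P_{M}) \notin \mathcal{X}'$.
The kernel of $T_{P}\mathcal{X} \to T_{z_{k}}$ is $\bigoplus_{i} T_{P_{i}}W_{k}$.
By \eqref{Gr1}, we obtain
\[
	-\frac{\epsilon}{2} \Big( h(z_{k}) + \sum_{i} h(P_{i}) \Big) - O(1)
	\leq \deg T_{P}\mathcal{X}
	\leq -\epsilon \sum_{i} h(P_{i}) + O(\eta_{k}).
\]
Hence $M\epsilon\eta_{k}/2 \leq c\eta_{k} + O(1)$, where $c$ is independent of $M$ and $k$, and $O(1)$ is independent of $k$.
This is absurd if $M > 2c/\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recipe}]
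For each soluble $f$, choose a rational zero $x(f)$, and put $y(f) = \Phi(x(f))$.
We pass to a set $\mathcal{S}$ of soluble forms, of positive upper Banach density, on which the following data are constant: the ambient spaces and the dimensions of the members $B$ of $y(f)$, and the set of valid relations $B \subset B'$ and $x^{2} \in B$.
Then $y(f)$ lies in a fixed product $\mathcal{Y}$ of Grassmannians.

We consider the members $B$ in turn.
If $h(B)$ is bounded on a subset of $\mathcal{S}$ of positive upper Banach density, then by Northcott's theorem we can shrink $\mathcal{S}$ so that $B$ is constant.
At the end, each non-constant member has height $\leq k$ only on a set of upper Banach density zero, for every $k$.
Hence there exist $\delta > 0$, forms $f_{k}$, and sets
\[
	\Sigma_{k} \subset \{ (g, y(f_{k}+g)) : g \in \{1, \dots, k\}^{m}, \ f_{k}+g \in \mathcal{S} \} \subset (\PP^{m} \times \mathcal{Y})(\Q)
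\]
such that $\#\Sigma_{k} \geq \delta k^{m}$ and every non-constant member has height $\geq k$ on $\Sigma_{k}$.

Consider sequences of irreducible subvarieties $W_{k} \subset \PP^{m} \times \mathcal{Y}$ over $\overline{\Q}$, given for infinitely many $k$, which have constant dimension and bounded degree and contain a proportion of $\Sigma_{k}$ bounded away from $0$.
Choose one of the least possible dimension, and replace $\Sigma_{k}$ by $\Sigma_{k} \cap W_{k}$.
By minimality and B\'ezout's theorem, a hypersurface of bounded degree not containing $W_{k}$ contains only $o(\#\Sigma_{k})$ points of $\Sigma_{k}$.
For large $k$, this has the following consequences.
\begin{itemize}
\item
$W_{k}$ is the zero set of the forms of a fixed degree which vanish on $\Sigma_{k}$.
So it is defined over $\Q$, and the uniform measures on the $\Sigma_{k}$ are generic.

\item
The equation $(f_{k}+g)(x) = 0$ and the valid relations $B \subset B'$ and $x^{2} \in B$ hold on $W_{k}$.
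The constant members are constant on $W_{k}$.

\item
$W_{k}$ dominates $\PP^{m}$, because a hypersurface of bounded degree contains only $O(k^{m-1})$ points of $\{1, \dots, k\}^{m}$.
\end{itemize}

For a sublist $J$, let $W_{k, J}$ be the projection of $W_{k}$ which retains $g$ and the members of $J$.
The image measures on the $W_{k, J}$ are generic.
Since the $W_{k}$ form a bounded family, there is a proper closed subset of $W_{k}$, of bounded degree, outside which $W_{k}$ is non-singular and its tangent space surjects onto those of $\PP^{m}$ and of all $W_{k, J}$.
By Lemma \ref{moving}, we can choose $P \in \Sigma_{k}$ outside this subset such that its projections $P_{J}$ satisfy
\[
	\deg T_{P_{J}}W_{k, J} \geq -o(h(P_{J})) \quad \text{for all $J$}.
\]
Let $x$ be the corresponding zero, and put $\tau = T_{P}W_{k}$.
Here we identify the tangent lattice of $\PP^{m}$ at the integral point $g$ with $V$.
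This changes degrees by $O(\log k)$, and we also have $h(P_{J}) = h(J) + O(\log k)$.

We obtain (2) and (3) by differentiating the equations which hold on $W_{k}$.
If all members of $J$ are constant, then $\tau_{J} = V \oplus 0$.
Otherwise $h(J) \geq k$, and the inequality in (4) follows.
Finally, $x$ is not a constant member, since (2) would then give $v(x) = 0$ for all $v \in V$.
Hence $H \geq k$.
\end{proof}

\section{Reduction to the geometry of numbers}

We call a sequence satisfying conditions (1)--(4) of Proposition \ref{recipe} a \emph{$\Phi$-sequence}.
The following theorem is unconditional.

\begin{theorem} \label{key}
There exists an absolute constant $n_{0}$ with the following property.
Let $n \geq 2$, and suppose that $n \geq n_{0}$ and $d \geq n+2$, or that $d \geq 2n+1$.
Then there exists a rule $\Phi$ which admits no $\Phi$-sequence.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{main_cor} under Theorem \ref{key}]
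By Proposition \ref{recipe} and Theorem \ref{key}, the soluble forms have upper Banach density zero.
The pairs with $d \geq n+2$ which are not covered satisfy $n < n_{0}$ and $d \leq 2n$, so they are finite in number.
This proves Theorem \ref{main}.
The singular forms also have density zero, so Theorem \ref{PV_local} gives the first assertion of the corollary.
The second holds because the Brauer group of a non-singular hypersurface of dimension $\geq 3$ comes from the ground field \cite[Appendix A]{PV}.
\end{proof}

In the rest of this section, we prepare the proof of Theorem \ref{key}.
Fix a $\Phi$-sequence.
All assertions below concern its sufficiently late terms, and $O(1)$ may depend on $n$ and $d$.
We write
\[
	X \preceq Y \quad \text{for} \quad X \leq Y + o(H).
\]

For a sublist $J$, let $D_{J}$ be the subspace of $\bigoplus_{B \in J} T_{B}$ spanned by the projection of $\tau$.
Let $C_{J} \subset S_{d} \oplus D_{J}^{\vee}$ be the annihilator of $\tau_{J} \subset V \oplus D_{J}$.
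Let $E_{J} \subset S_{d}$ be the subspace spanned by the projection of $C_{J}$.
Thus $E_{J}$ is the space of linear conditions imposed on $v$ when the members of $J$ are kept fixed.

\begin{lemma}[conormal spaces] \label{conormal}
Let $J$ be a sublist.
\begin{enumerate}
\item
$C_{J}$ embeds both in $S_{d}$ and in $D_{J}^{\vee}$.
In particular, $\rk E_{J} \leq \rk D_{J}$.

\item
If $J \subset J'$, then $E_{J} \subset E_{J'}$, and the codimension is at most the rank of $\ker(D_{J'} \to D_{J})$.

\item
If $J$ contains $x$, then $C_{J} \otimes \Q$ contains an element $(x^{d}, \eta)$ in which $\eta$ depends only on $\dot{x}$.
In particular, $x^{d} \in E_{J}$.

\item
If $E_{J} \neq 0$, then $h(J) \to \infty$ and
\[
	0 \leq h(E_{J}) \leq h(C_{J}) \leq \deg D_{J} + o(h(J)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\tau_{J}$ surjects onto $D_{J}$ and onto $V$.
For (2), note that $C_{J} \otimes \Q$ consists of those $(\xi, \eta) \in C_{J'} \otimes \Q$ for which $\eta$ vanishes on the kernel in question.
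By Proposition \ref{recipe} (2), the linear function $v(x)$ on $\tau$ factors through $\dot{x}$, which gives (3).
Finally, $C_{J}$ is dual to $(V \oplus D_{J})/\tau_{J}$, so $h(C_{J}) = \deg D_{J} - \deg \tau_{J} + O(1)$.
If $E_{J} \neq 0$, then $\tau_{J} \neq V \oplus 0$, and (4) follows from Proposition \ref{recipe} (4).
\end{proof}

In the rules used below, every member has height $O(H)$, so the error in (4) is $o(H)$.

We now introduce the main objects.
Put
\[
	\Lambda_{j} = S_{j}/\Z x^{j}, \qquad b = \mu(\Lambda_{1}), \qquad \Delta(\beta) = \deg \Lambda_{d}(\beta),
\]
and let $A_{j}(\beta) \subset S_{j}$ be the inverse image of $\Lambda_{j}(\beta)$.
For a subspace $F \subset S_{j}$ containing $x^{j}$, we write $\overline{F} = F/\Z x^{j}$, so that $\deg \overline{F} = jH - h(F)$.
For a subspace $B \subset S_{2}$ and $j \geq 2$, we put
\[
	B^{(j)} = S_{j} \cap (B \otimes S_{1}^{\otimes (j-2)}).
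\]
Every $q \in B^{\vee}$ defines a contraction $B^{(j)} \to S_{j-2}$ of norm $\leq |q|$.
It takes values in $B^{(j-2)}$ if $j \geq 4$.

\begin{lemma}[contractions] \label{contraction}
Let $1 \leq j \leq d$ and $\beta > 0$.
\begin{enumerate}
\item
The slopes of $\Lambda_{j}$ lie between $-O(1)$ and $b$, and their sum is $jH+O(1)$.
Moreover, $H/n - O(1) \leq b \leq H$.

\item
A subspace of $T_{x}$ of rank $r$ has degree $\leq (r+1)H + O(1)$.

\item
$A_{d}(\beta) \subset A_{2}(\beta)^{(d)}$.
For every subspace $B \subset S_{2}$, the slopes of $S_{d}/B^{(d)}$ are at most $h(B)+O(1)$.

\item
If $x^{d} \in F \subset S_{d}$, then $\deg \overline{F} \leq \Delta(\beta) + \beta \rk \overline{F} + O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $\Lambda_{j}$ is a quotient of a fixed lattice and has degree $jH+O(1)$.
For $j \geq 2$, contraction with a coordinate induces a map $\Lambda_{j} \to \Lambda_{j-1}$ of norm $\leq 1$.
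These maps have no common kernel, because a symmetric tensor of the form $w \otimes x^{j-1}$ is a multiple of $x^{j}$.
Hence $\mu(\Lambda_{j}) \leq b$.
The plane spanned by $x$ and a shortest vector of $\Lambda_{1}$ has height $H-b \geq 0$.
This proves (1).
Part (2) follows because $T_{x}$ is $\Lambda_{1}$ with its slopes shifted by $H$.

A tensor lies in $B^{(d)}$ if and only if all its coordinate contractions to $S_{2}$ lie in $B$.
These contractions do not increase norms, and the slopes of $S_{2}/B$ are at most $h(B)+O(1)$.
This gives (3).
Part (4) follows from Lemma \ref{lattice} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{key} for $d \geq 2n+1$]
Take $\Phi(x) = (x)$.
By Lemma \ref{conormal}, $E_{x}$ contains $x^{d}$ and has rank $\leq n$.
By Lemmas \ref{conormal} and \ref{contraction},
\[
	dH - (n-1)H \preceq h(E_{x}) \preceq \deg D_{x} \preceq (n+1)H.
\]
Since $H \to \infty$, this forces $d \leq 2n$.
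\end{proof}

\section{Proof of Theorem \ref{key}}

In this section, $d \geq n+2$, and $n$ is larger than an absolute constant.
The notation $X \ll Y$ means that $X \leq cY$ for all late terms, where $c$ is an \emph{absolute} constant.
Put
\[
	R = H/b, \qquad \beta = 10^{-6}b.
\]
By Lemma \ref{contraction} (1), we have $1 \leq R \leq n+o(1)$.
In particular, $b \to \infty$ and $o(H) = o(b)$.

We use the rule $\Phi(x) = (x, U, A, A^{\sharp}, A^{+}, B_{1}, B_{2})$.
Here $U \subset S_{1}$ is the plane spanned by $x$ and a shortest vector of $\Lambda_{1}$, and the other members are the following subspaces of $S_{2}$:
\begin{gather*}
	A^{+} = A_{2}(b/4), \qquad A = A^{+}(-b), \qquad A^{\sharp} = A + \Q x^{2}, \\
	B_{1} = A_{2}(\beta), \qquad B_{2} = A_{2}(\beta/4).
\end{gather*}
Thus $A$ is spanned by the vectors of $A^{+}$ of norm $\leq e^{b}$.
All members have height $O(H)$.
We suppose that a $\Phi$-sequence exists and derive a contradiction.

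\begin{lemma} \label{transversal}
Let $Y \subset S_{1}$ and $B \subset S_{2}$ be subspaces.
Then
\[
	h(x \cdot Y + B) \geq H \rk Y - 2b \rk B - O(1).
\]
In particular, $K_{B} = \{ w : x \cdot w \in B \}$ satisfies $H \rk K_{B} \leq h(B) + 2b \rk B + O(1)$.
\end{lemma}

\begin{proof}
Over $\Q$, the kernel of $S_{2} \to \Lambda_{1} \otimes \Lambda_{1}$ is $x \cdot S_{1}$.
It meets $x \cdot Y + B$ in $x \cdot Y'$ for some $Y' \supset Y$.
The quotient of $x \cdot Y + B$ by $x \cdot Y'$ has rank $\leq \rk B$ and embeds in $\Lambda_{1} \otimes \Lambda_{1}$, so its degree is at most $2b \rk B + O(1)$.
The map $w \mapsto x \cdot w$ multiplies norms by a factor between $|x|$ and $2|x|$.
Its image has index $2$ in its saturation, as we see by completing $x$ to a basis of $S_{1}$.
Hence $h(x \cdot Y') = H \rk Y' + h(Y') + O(1) \geq H \rk Y - O(1)$.
For the last assertion, take $Y = K_{B}$.
\end{proof}

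The next proposition says that the slopes of $\Lambda_{d}$ which are comparable to $b$ have a large sum.

\begin{proposition} \label{many}
We have $nH/200 \preceq \Delta(\beta)$.
\end{proposition}

\begin{proof}
\emph{Step 1.}
Take $J = (x, U)$.
By Proposition \ref{recipe} (3), the kernel of $D_{J} \to T_{U}$ lies in $\Hom(\Z x, \overline{U})$, which has rank $1$ and degree $H+b$.
Since $h(U) = H-b$, inequality \eqref{Gr1} gives
\[
	\deg D_{J} \preceq (n+1)(H-b) + H + b = (n+2)H - nb, \qquad \rk D_{J} \leq 2n-1.
\]
As $d \geq n+2$, Lemma \ref{conormal} shows that $nb \preceq \deg \overline{E_{J}}$.
By Lemma \ref{contraction} (4),
\begin{equation} \label{start}
	H/2 \preceq nb/2 \preceq \Delta(b/4).
\end{equation}
This proves the proposition for the terms with $R \leq 100$.
From now on, let $R > 100$.

\emph{Step 2.}
We claim that
\begin{equation} \label{contact}
	h(A^{\sharp}/A) \preceq 3H/2 \quad \text{if $x^{2} \notin A$}.
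\end{equation}
The lattice $(A^{+}/A)^{\vee}$ is spanned by functionals $q$ of norm $\leq e^{-b+O(1)}$.
By Lemma \ref{contraction} (3), contraction with such a $q$ defines a map $\Lambda_{d}(b/4) \to \Lambda_{d-2}$.
It sends a vector of norm $\leq e^{-b/4}$ to a vector of norm $< e^{-b}$, which must be $0$.
Hence the image of each $\xi \in A_{d}(b/4)$ under the natural map
\[
	\pi \colon A_{d}(b/4) \to (A^{+}/A) \otimes S_{1}^{\otimes (d-2)}
\]
has the form $u \otimes x^{d-2}$.
Contracting $\xi$ with two functionals $q, q'$ in either order, we get $q(u)q'(x^{2}) = q'(u)q(x^{2})$.
Since $x^{2} \notin A$, this means that $u \in A^{\sharp}/A$.
So the image of $\pi$ spans the line $(A^{\sharp}/A) \otimes x^{d-2}$.
The kernel of $\pi$ has height $\geq 0$, and therefore
\[
	dH - \Delta(b/4) = h(A_{d}(b/4)) \geq h(A^{\sharp}/A) + (d-2)H.
\]
Now \eqref{contact} follows from \eqref{start}.

\emph{Step 3.}
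Take $J = (x, A, A^{\sharp}, A^{+})$, and write $D = D_{J}$.
Put $A' = A_{2}(b/8)$.
By Lemma \ref{contraction} (1),
\begin{equation} \label{Aprime}
	\rk A' \leq 17R, \qquad h(A') \preceq 2H.
\end{equation}
Let $D_{0} \subset D$ be defined by $\dot{x} = 0$.
Let $\phi \colon D \to \Hom(A^{+}, S_{2}/A')$ be given by $\dot{A}^{+} \bmod A'$, and put $s = \rk \phi(D_{0})$.
We estimate $\deg D$ in two ways, using Proposition \ref{recipe} (3) throughout.

On $D_{0}$, we have $\dot{A}^{+} \in \Hom(\overline{A^{+}}, S_{2}/A^{+})$.
If moreover $\dot{A}^{+} = 0$, then $\dot{A} \in \Hom(A, A^{+}/A)$.
If also $\dot{A} = 0$, then $\dot{A}^{\sharp}$ vanishes on $A$ and on $x^{2}$, so it is $0$.
By the definitions of $A^{+}$ and $A$, both of these $\Hom$ lattices have slopes $\preceq 0$.
Hence
\begin{equation} \label{negative}
	\text{every subspace of $D_{0}$ has degree $\preceq 0$}.
\end{equation}
The same filtration shows that $D_{0} \cap \ker \phi$ has rank $\leq 2(\rk A')^{2}$.
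The image $\phi(D_{0})$ lies in $\Hom(\overline{A^{+}}, S_{2}/A')$, whose slopes are $\preceq -b/8$.
Finally, $D/D_{0}$ embeds in $T_{x}$.
Thus
\begin{equation} \label{first}
	\deg D \preceq (n+1)H - sb/8, \qquad \rk D \leq n + s + 578R^{2}.
\end{equation}

\emph{Step 4.}
Let $D_{1}$ be the kernel of the map $D \to \Hom(A, S_{2}/A')$ obtained from $\phi$ by restriction to $A$.
This map has rank $\leq s+n$, and its target has slopes $\preceq b + b/8$.
Hence
\[
	\deg D/D_{1} \preceq 2b(s+n).
\]
Let $D_{2} \subset D_{1}$ be defined by $x \cdot \dot{x} \in A'$.
By Lemma \ref{transversal} and \eqref{Aprime}, we have $\rk K_{A'} \leq 36$, so the image of $D_{2}$ in $T_{x}$ has rank $\leq 35$.
By Lemma \ref{contraction} (2) and \eqref{negative},
\[
	\deg D_{2} \preceq 36H.
\]

On $D_{1}$, the homomorphism $\dot{A}^{\sharp} \bmod A'$ vanishes on $A$ and sends $x^{2}$ to $x \cdot \dot{x}$.
If $x^{2} \in A$, it follows that $D_{1} = D_{2}$.
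Otherwise, this homomorphism embeds $D_{1}/D_{2}$, with finite cokernel, in
\[
	\Hom(A^{\sharp}/A, \ (x \cdot Y + A')/A'),
\]
where $Y$ is spanned by $x$ and the values of $\dot{x}$ on $D_{1}$.
Put $r = \rk D_{1}/D_{2}$, so that $r+1 \leq \rk Y \leq n+1$.
By \eqref{contact}, \eqref{Aprime}, and Lemma \ref{transversal},
\begin{align*}
	\deg D_{1}/D_{2}
	&\leq r\, h(A^{\sharp}/A) + h(A') - h(x \cdot Y + A') \\
	&\preceq \tfrac{3}{2}rH + 2H - (r+1)H + 34H \leq \tfrac{1}{2}nH + 35H.
\end{align*}
In both cases, we conclude that
\begin{equation} \label{second}
	\deg D \preceq 2b(s+n) + \tfrac{1}{2}nH + 71H.
\end{equation}

\emph{Step 5.}
If $s \leq nR/20$, then \eqref{second} gives $\deg D \preceq 0.7\,nH$, since $R > 100$ and $n$ is large.
If $s > nR/20$, we use \eqref{first}.
In either case, $\deg D \preceq (n+1)H - nH/160$.
By Lemma \ref{conormal},
\[
	nH/160 \preceq \deg \overline{E_{J}}.
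\]
The same lemma gives $0 \preceq \deg D$.
Hence \eqref{first} implies $s \leq 9nR$, and so $\rk E_{J} \leq \rk D \leq 600nR$.
By Lemma \ref{contraction} (4), we obtain $nH/160 \preceq \Delta(\beta) + 600 \cdot 10^{-6}nH$.
The proposition follows.
\end{proof}

In the next two statements, $B$ is either $B_{1}$ or $B_{2}$.
We write $B = A_{2}(\beta')$ with $\beta' = \beta$ or $\beta/4$.
By Lemma \ref{contraction} (1),
\begin{equation} \label{rankB}
	\rk B \ll R, \qquad h(B) \leq \rk B \cdot a(B) \ll R\,a(B).
\end{equation}

\begin{lemma} \label{weight}
Let $F$ be a subspace with $x^{d} \in F \subset B^{(d)}$ and $\deg \overline{F} \geq nH/400$.
Then:
\begin{enumerate}
\item
$a(B) \ll b/n$.

\item
Every subspace $F' \subset F$ of codimension $\leq n/2000$ is non-zero and satisfies
\[
	h(F') \geq 10^{-7} n^{2}R\,a(B) - O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a = a(B) \geq 0$, and take a non-zero $q \in B^{\vee}$ of norm $\leq e^{-a+O(1)}$.
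We have $q(x^{2}) \neq 0$.
Indeed, otherwise $q$ would be a non-zero integral functional of bounded norm on $\overline{B}$, although $\overline{B}$ is spanned by vectors of norm $\leq e^{-\beta'} \to 0$.

Let $1 \leq i \leq I := \lfloor n/2000 \rfloor$.
The $i$-fold contraction $q^{i} \colon F \to S_{d-2i}$ has norm $\leq e^{-ia+O(1)}$, and it sends $x^{d}$ to a non-zero multiple of $x^{d-2i}$.
Let $F_{i}$ be its kernel, and put $F_{i}^{+} = F_{i} + \Q x^{d}$ and $r_{i} = \rk F/F_{i}^{+}$.
Then $q^{i}$ induces injections
\[
	F_{i}^{+}/F_{i} \to \Z x^{d-2i}, \qquad F/F_{i}^{+} \to \Lambda_{d-2i}.
\]
By Lemma \ref{lattice} (3), the first gives $h(F_{i}^{+}) \geq (d-2i)H - O(1)$, and the second gives $\deg F/F_{i}^{+} \leq r_{i}(b-ia) + O(1)$.
Therefore
\[
	nH/400 \leq \deg \overline{F} \leq 2iH + r_{i}(b-ia) + O(1),
\]
and so $r_{i}(b-ia) \geq nH/1000$.
Taking $i = I$, we get $Ia < b$, which proves (1).
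We also get $r_{i} \geq nR/1000$ for every $i \leq I$.

Put $F'_{i} = F' \cap F_{i}$, $F'_{0} = 0$, and $F'_{I+1} = F'$.
Since $R \geq 1$, we have $\rk F'/F'_{i} \geq nR/2000$ for $1 \leq i \leq I$.
The map $q^{i}$ is injective on $F'_{i+1}/F'_{i}$, so this lattice has height $\geq ia \rk (F'_{i+1}/F'_{i}) - O(1)$.
Summing over $0 \leq i \leq I$, we obtain
\[
	h(F') \geq a \sum_{i=1}^{I} \rk F'/F'_{i} - O(1) \geq \frac{aInR}{2000} - O(1).
\]
This proves (2).
\end{proof}

By Proposition \ref{many} and Lemma \ref{contraction} (3), we can apply Lemma \ref{weight} to $F = A_{d}(\beta')$.
Together with \eqref{rankB}, this gives
\begin{equation} \label{smallB}
	a(B) \ll b/n, \qquad h(B) \ll b.
\end{equation}

\begin{proposition} \label{concentrate}
Put $E = E_{(x, B)}$.
\begin{enumerate}
\item
$E_{B}$ has codimension $\ll 1$ in $E$.

\item
$\deg D_{B} \ll nR\,a(B) + O(1)$, and $h(E) \ll H$.

\item
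Let $G \subset S_{d}$ be a subspace containing $x^{d}$ such that the slopes of $S_{d}/G$ are $\preceq \beta'/4$.
Then $E \cap G$ has codimension $\ll n$ in $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $D = D_{(x, B)}$ and $C = C_{(x, B)}$.
On the kernel of $D \to D_{B}$, we have $x \cdot \dot{x} \in B$.
By Lemma \ref{transversal}, \eqref{rankB}, and \eqref{smallB}, we have $\rk K_{B} \ll 1$.
So this kernel has rank $\ll 1$, and it has degree $\ll H$ by Lemma \ref{contraction} (2).
Now (1) follows from Lemma \ref{conormal} (2).

Let $D_{0} \subset D$ be defined by $\dot{x} = 0$.
It is a subspace of $\Hom(\overline{B}, S_{2}/B)$, whose slopes are $\preceq 0$.
The slopes of $S_{2}/B$ are $\geq -O(1)$ and have sum $h(B)+O(1) \ll b$, so only $\ll 1$ of them exceed $\beta'/4$.
Since $\rk B \ll n$, all but $\ll n$ slopes of $\Hom(\overline{B}, S_{2}/B)$ are $\preceq -3\beta'/4$.
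Hence there is an absolute constant $c$ such that
\begin{equation} \label{gap}
	\deg D' \preceq -\tfrac{3}{4}\beta'(\rk D' - cn) \quad \text{for every subspace $D' \subset D_{0}$}.
\end{equation}
Since $D/D_{0}$ embeds in $T_{x}$, Lemma \ref{conormal} (4) gives
\begin{equation} \label{budget}
	0 \leq h(C) \preceq \deg D \preceq (n+1)H + \deg D_{0}.
\end{equation}
By \eqref{gap} and \eqref{budget}, we have $\rk D_{0} \ll nR$, and so $\rk D_{B} \ll nR$.
The first inequality of (2) now follows from \eqref{Gr2} and \eqref{rankB}.
By \eqref{smallB}, it implies $\deg D_{B} \ll H$.
Hence $h(E) \preceq \deg D \ll H$.

We prove (3).
Let $C' \subset C$ be the inverse image of $G$, and let $\rho = \rk C/C'$ be the codimension to be bounded.
Since $C/C'$ embeds in $S_{d}/G$, inequality \eqref{budget} gives
\begin{equation} \label{upper}
	h(C') \preceq (n+1)H + \deg D_{0} + \rho\beta'/4.
\end{equation}
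Let $C''$ be the kernel of the restriction map $C' \to D_{0}^{\vee}$.
By Lemma \ref{conormal} (1) and (3), $C''$ has rank $\leq n$, and the span of its image in $S_{d}$ contains $x^{d}$.
Hence $dH - nb \preceq h(C'')$ by Lemma \ref{contraction} (1).

The image of $C'$ in $D_{0}^{\vee}$ spans $(D_{0}/D')^{\vee}$ for some subspace $D' \subset D_{0}$.
Since $\rk C \leq \rk D \leq \rk D_{0} + n$, we have $\rk D' \geq \rk D_{0} - \rk C' \geq \rho - n$.
As $C'/C''$ embeds in $(D_{0}/D')^{\vee}$ with finite cokernel,
\begin{equation} \label{lower}
	dH - nb + \deg D_{0} - \deg D' \preceq h(C').
\end{equation}
Combining \eqref{gap}, \eqref{upper}, and \eqref{lower}, we obtain
\[
	\tfrac{3}{4}\beta'(\rho - n - cn) \preceq -\deg D' \preceq nb + \rho\beta'/4.
\]
Since $b \ll \beta'$, this gives $\rho \ll n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key} for $d \geq n+2$ and $n \geq n_{0}$]
First, we improve \eqref{smallB} for $B_{2}$.
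We apply Proposition \ref{concentrate} to $B = B_{1}$ and $G = A_{d}(\beta/4)$.
The lattice $E/(E \cap G)$ has rank $\ll n$ and embeds in $S_{d}/G$, so
\[
	h(E \cap G) \ll H + nb \ll nb.
\]
All slopes of $\overline{G}$ are positive, so $\deg \overline{E \cap G} \leq \deg \overline{G} + O(1)$.
Hence $h(G) \ll nb$.
On the other hand, Lemma \ref{weight} (2) applies to $B_{2}$ and $F = F' = G$.
It gives $n^{2}R\,a(B_{2}) \ll nb$.
By \eqref{rankB},
\begin{equation} \label{tiny}
	h(B_{2}) \ll b/n.
\end{equation}

Next, we take $B = B_{2}$ and $G = B^{(d)}$, and we put $E = E_{(x, B)}$ and $a = a(B)$.
By Lemma \ref{contraction} (3), the slopes of $S_{d}/G$ are at most $h(B)+O(1)$.
By \eqref{tiny}, this is less than $\beta/16$ because $n$ is large.
So Proposition \ref{concentrate} (3) applies, and $F = E \cap G$ has codimension $\ll n$ in $E$.
It follows that
\[
	h(F) \ll H + n\,h(B) \ll H.
\]
Since $n$ is large, we get $\deg \overline{F} = dH - h(F) \geq nH/400$.

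By Proposition \ref{concentrate} (1), the subspace $F' = E_{B} \cap G$ has codimension $\ll 1$ in $F$.
So Lemma \ref{weight} (2) applies to $F'$.
In particular, $E_{B} \neq 0$.
By Lemma \ref{conormal} (4), we have $h(B) \to \infty$, and hence $a \to \infty$.

The height of $B$ may be far smaller than $H$, so from this point on we allow only errors of size $o(a)$.
The lattice $E_{B}/F'$ has rank $\ll n$ and embeds in $S_{d}/G$.
Hence
\[
	\deg E_{B}/F' \ll n\,h(B) \ll nRa.
\]
Lemma \ref{conormal} (4) for the sublist $J = (B)$, together with Proposition \ref{concentrate} (2), gives
\[
	h(E_{B}) \leq \deg D_{B} + o(h(B)) \ll nRa.
\]
Therefore, by Lemma \ref{weight} (2),
\[
	10^{-7}n^{2}Ra - O(1) \leq h(F') = h(E_{B}) + \deg E_{B}/F' \ll nRa.
\]
Since $a \to \infty$ and $R \geq 1$, this bounds $n$ by an absolute constant.
For $n \geq n_{0}$, we have reached a contradiction.
\end{proof}

\begin{remark}
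The assumption $d \geq n+2$, as opposed to $d \geq n+1$, is used only in Step 1 of the proof of Proposition \ref{many}.
There it yields the small amount \eqref{start} of short vectors, which the rest of the proof amplifies.
\end{remark}

\begin{remark}
The constant $n_{0}$ can be computed from \S4, but it is very large, and we have not tried to reduce it.
The pairs with $n < n_{0}$ and $n+2 \leq d \leq 2n$, among them plane quartics and quintic surfaces, are not treated in this article.
The argument of \S2 gives no rate of convergence in Theorem \ref{main}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bhargava_hyp}
M. Bhargava, \emph{Most hyperelliptic curves over $\Q$ have no rational points}, arXiv:1308.0395.

\bibitem{Bhargava_cubic}
M. Bhargava, \emph{A positive proportion of plane cubics fail the Hasse principle}, arXiv:1402.1131.

\bibitem{Bost}
J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

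\bibitem{BLS}
T. Browning, P. Le Boudec, and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. (2) \textbf{197} (2023), 1115--1203.

\bibitem{BZ}
T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem{CHM}
L. Caporaso, J. Harris, and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem{Cassels}
J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Classics in Mathematics, Springer, 1997.

\bibitem{Clemens}
H. Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 629--636.

\bibitem{CR}
H. Clemens and Z. Ran, \emph{Twisted genus bounds for subvarieties of generic hypersurfaces}, Amer. J. Math. \textbf{126} (2004), 89--120.

\bibitem{Ein}
L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. \textbf{94} (1988), 163--169.

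\bibitem{Fujiwara}
M. Fujiwara, \emph{Hasse principle in algebraic equations}, Acta Arith. \textbf{22} (1972/73), 267--276.

\bibitem{Hirakawa}
Y. Hirakawa, \emph{Primes of the form $X^{3}+NY^{3}$ and a family of non-singular plane curves which violate the local-global principle}, arXiv preprint, July 2020.

\bibitem{OpenAI}
OpenAI, \emph{Vojta's conjecture and strong Bombieri-Lang}, preprint, 11 December 2026.

\bibitem{Peyre}
E. Peyre, \emph{Libert\'e et accumulation}, Doc. Math. \textbf{22} (2017), 1615--1659.

\bibitem{Poonen}
B. Poonen, \emph{The Hasse principle for complete intersections in projective space}, Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001, 307--311.

\bibitem{PV}
B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, with appendices by J.-L. Colliot-Th\'el\`ene and N. M. Katz, Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004, 175--184.

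\bibitem{SW}
P. Sarnak and L. Wang, \emph{Some hypersurfaces in $\PP^{4}$ and the Hasse-principle}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{321} (1995), 319--322.

\bibitem{Selmer}
E. S. Selmer, \emph{The Diophantine equation $ax^{3}+by^{3}+cz^{3}=0$}, Acta Math. \textbf{85} (1951), 203--362.

\bibitem{Voisin}
C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213.

\bibitem{Vojta}
P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. \textbf{1239}, Springer, 1987.

\bibitem{Vojta_moving}
P. Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. \textbf{118} (1996), 989--996.

\bibitem{Conductor}
\emph{Counting elliptic curves over $\Q$ by conductor}, preprint, arXiv:2612.24983.

\bibitem{Uniformity}
\emph{On Serre's uniformity question and the Bombieri-Lang conjecture}, preprint, arXiv:2612.13015.

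\end{thebibliography}

\end{document}
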